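\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}[theorem]{Question}

\title[Vanishing viscosity limits]{Vanishing viscosity limits of hyperbolic systems need not be weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Conservation laws, one space dimension, vanishing viscosity, convex entropy, Hugoniot locus, oscillations, measure-valued solutions.}
\subjclass[2020]{Primary 35L65; Secondary 35B25, 35L67}

\begin{abstract}
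We study the vanishing viscosity method for strictly hyperbolic systems of conservation laws in one space dimension which carry a uniformly convex entropy. The method is known to produce weak solutions for data of small total variation (Bianchini and Bressan) and, given a uniform bound, for genuinely nonlinear $2\times2$ systems (DiPerna).

We show that it fails for general systems and large data. For any finite degree of smoothness we construct a system and one initial datum of that smoothness, with finite total variation, whose approximations by the identity viscosity are uniformly bounded. No subsequence of them converges strongly, and none of their weak limits is a weak solution. The oscillations are created by a single Lax shock.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider an $n\times n$ system of conservation laws on the line,
\begin{equation}\label{system}
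\partial_tU+\partial_xf(U)=0,\qquad U(x,0)=U^0(x),
\end{equation}
together with its viscous approximation
\begin{equation}\label{viscous}
\partial_tU^\ep+\partial_xf(U^\ep)=\ep\,\partial_x^2U^\ep,\qquad U^\ep(x,0)=U^0(x).
\end{equation}
The system is \emph{strictly hyperbolic} if $Df$ has $n$ distinct real eigenvalues. Functions $\eta,q$ with $\nabla q=\nabla\eta\,Df$ form an \emph{entropy pair}.

The vanishing viscosity method seeks to solve \eqref{system} by letting $\ep\to0$ in \eqref{viscous}. It succeeds for scalar equations (see \cite{Da}). Bianchini and Bressan \cite{BB} proved that it succeeds for every strictly hyperbolic system if $U^0$ has small total variation. For large data, Tartar \cite{Ta} proposed to deduce convergence from a uniform bound and from entropy dissipation. DiPerna \cite{D1} carried this out for genuinely nonlinear $2\times2$ systems.

For a general system, a uniform bound yields only a measure-valued solution \cite{D2}. To our knowledge the following question has remained open: \emph{in one space dimension, for a strictly hyperbolic system with a convex entropy, does a uniformly bounded family $U^\ep$ always have a subsequence converging to a weak solution?} The answer is no, even for regular data.

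\begin{theorem}\label{main}
Let $k\ge3$ and $n=k^3+2k+2$. There exist a smooth, strictly hyperbolic flux $f\colon\R^n\to\R^n$, an entropy which is uniformly convex on an open convex set $\mathcal V$, and a datum $U^0\in C^{k-1}(\R;\mathcal V)$ with compactly supported derivative, such that the solutions of \eqref{viscous} on $\R\times[0,4]$ have the following properties.
\begin{enumerate}[(i)]
\item For all small $\ep$, the values of $U^\ep$ lie in a fixed compact subset of $\mathcal V$.
\item There is no sequence $\ep\to0$ along which $U^\ep$ converges in $L^1_{\rm loc}$.
\item No weak-$*$ limit point of $U^\ep$ as $\ep\to0$ is a weak solution of \eqref{system}.
\end{enumerate}
\end{theorem}

The datum does not depend on $\ep$ and has finite total variation. Thus the smallness assumption in \cite{BB} cannot be exchanged for a convex entropy and a uniform bound. Every Young measure generated by $U^\ep$ differs from a Dirac mass on a set of positive measure.

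\subsection{Rank-one connections and shock waves}

A related work is that of Krupa and Sz\'ekelyhidi \cite{KS}. In the framework of \cite{KMS}, they study compactness through the matrices with rows $(U_i,f_i(U))$ and $(\eta(U),q(U))$. Their idea is to decide which oscillations are possible from the global geometry of the Hugoniot locus and the entropy dissipated along it. Rank-one connections, which support oscillations, are the jumps that dissipate nothing. They exclude these, and $T_4$ configurations, for large classes of $2\times2$ systems verifying the Liu condition.

Our example can be described in similar terms. We build a system for unknowns $(a,V)$ with two lines of states, $\{a=1,\ V\in\R e\}$ and $\{a=-1,\ V\in\R e\}$. Any two states on the same line are rank-one connected. The Rankine--Hugoniot condition pairs the first line with the second through stationary shocks. Near $V=0$ these are Lax shocks and dissipate entropy strictly, while the waves along both lines travel away from the shock. Such a shock can emit an arbitrary small signal and pay for it out of its own dissipation. We then adjoin an entropy row to the system as one more equation, so that the flux detects the emitted oscillations.

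\subsection{Viscous shock layers}

The main task is to make viscosity select an oscillating signal. Informally, the shock layer that we construct acts on incoming waves like the operator $(\ep\partial_t)^{-k}$. We send in several waves with different speeds, whose effects cancel when $\ep=0$. Viscosity damps them at different rates. What remains is amplified to a signal of size one and frequency $\ep^{-1/2}$. This frequency is high enough to prevent compactness, and low enough to survive the viscosity for a time of order one.

\subsection{Genuine nonlinearity}

Our systems are designed for the purpose and do not come from physics. One characteristic field has a nonconvex flux, and the others are linearly degenerate. We do not know the answer to the following.

\begin{question}
Can the conclusion of Theorem \ref{main} hold if every field is genuinely nonlinear or linearly degenerate? Can it hold for $n=2$, or for $U^0\in C^\infty$?
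\end{question}

\subsection{Plan for the paper}

Section \ref{sec:hyp} contains two sets of hypotheses and the two theorems which together give Theorem \ref{main}. Systems verifying the hypotheses are built in Section \ref{sec:systems}. Section \ref{sec:proof} shows that the hypotheses force the viscous approximations to oscillate. A lemma on scalar shocks is proved in the Appendix.

\section{Main Theorems: Oscillations under Hypotheses $(\mathcal H1)$ and $(\mathcal H2)$}\label{sec:hyp}

\subsection{Hypotheses $(\mathcal H1)$}

For $a\in\R$, $V\in\R^N$ and smooth $h,M$, consider
\begin{equation}\label{tri}
\partial_ta+\partial_xh(a)=0,\qquad \partial_tV+\partial_x(M(a)V)=0.
\end{equation}

\textbf{Hypotheses $(\mathcal H1)$ on the flux}
\begin{enumerate}[(i)]
\item The function $h$ is even, negative on $(-1,1)$, and equal to $|a|-1$ for $|a|\ge\frac12$.
\item For each $a$, the eigenvalues of $M(a)$ and the number $h'(a)$ are $N+1$ distinct real numbers. Moreover $M=M_L$ for $a\ge\frac12$ and $M=M_R$ for $a\le-\frac12$, where $M_L,M_R$ are constant matrices whose eigenvalues have modulus at least $1$.
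\item There are smooth symmetric matrices $\Gamma(a)$ and $T(a)>0$ such that
\begin{equation}\label{GT}
M=h'I+\Gamma T^{-1},\qquad \Gamma'=-h''T.
\end{equation}
\end{enumerate}

Put $S=T^{-1}$, which is constant on $a\ge\frac12$ and on $a\le-\frac12$. Fix $c_*$ larger than all values of $h'$ and all eigenvalues of $M$, and define
\[
\eta_0=\tfrac12V\cdot SV,\qquad q_0=\tfrac12V\cdot SMV,\qquad\Theta=q_0-c_*\eta_0 .
\]
Our system for $U=(a,V,z)\in\R^{N+2}$ has the flux
\begin{equation}\label{flux}
f(a,V,z)=\big(h(a),\ M(a)V,\ c_*z+\Theta(a,V)\big).
\end{equation}

\begin{lemma}[Hyperbolicity and entropy]\label{entropy}
Under Hypotheses $(\mathcal H1)$, $(\eta_0,q_0)$ is an entropy pair for \eqref{tri}, and $\Theta(a,\cdot)$ is negative definite. The flux \eqref{flux} is strictly hyperbolic. It has an entropy which is uniformly convex on $\mathcal V=\{|a|<2,\ |(V,z)|<r_*\}$ for some $r_*>0$.
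\end{lemma}

\begin{proof}
The matrix $SM=h'S+S\Gamma S$ is symmetric, so $\nabla_Vq_0=\nabla_V\eta_0\,M$. Since $S\Gamma'S=-h''S$,
\[
(SM)'=h'S'+S'\Gamma S+S\Gamma S',\qquad SM'=S\Gamma S'.
\]
Hence $\partial_aq_0=h'\partial_a\eta_0+\nabla_V\eta_0\,M'V$, and $(\eta_0,q_0)$ is an entropy pair. The matrix $M$ is self-adjoint for the inner product given by $S$, with eigenvalues below $c_*$. Thus $\Theta$ is negative definite.

The Jacobian of \eqref{flux} is block triangular with diagonal blocks $h'$, $M$, $c_*$. For $\zeta=z-\eta_0$ we have $\nabla\zeta\,Df=c_*\nabla\zeta$. Therefore $\eta=\frac12a^2+\eta_0+\zeta^2$ is an entropy. At $(a,0,0)$ its Hessian is $\diag(1,S(a),2)$.
\end{proof}

\subsection{Hypotheses $(\mathcal H2)$}

Let $\bar a(y)$ be the viscous profile defined by $\bar a'=h(\bar a)$, $\bar a(0)=0$. It is odd, it decreases from $1$ to $-1$, and $|\bar a'|\le Ce^{-|y|}$. Fix $Y$ such that $|\bar a|\ge\frac34$ for $|y|\ge Y$. In the variables $y=x/\ep$, $\tau=t/\ep$, an antiderivative of $V$ evolves on this profile by the operator
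\[
L=\partial_y^2-M(\bar a(y))\,\partial_y .
\]

\textbf{Hypotheses $(\mathcal H2)$ on the shock layer}

There are an integer $k\ge3$ and a weighted space $\mathbb H$ of $L^2$ type, with a matrix weight between $C^{-1}e^{-C|y|}$ and $Ce^{C|y|}$, such that:
\begin{enumerate}[(i)]
\item $L$ generates an analytic semigroup on $\mathbb H$. It commutes with a real bounded projection $\Pi$ of rank $k$, and for some $c>0$
\[
\|e^{\tau L}(I-\Pi)F\|_{C^1[-Y,Y]}\le C\tau^{-3/4}e^{-c\tau}\|F\|_{\mathbb H}.
\]
\item (a Jordan chain) The range of $\Pi$ has a real basis $\Phi_1,\dots,\Phi_k$ with $L\Phi_i=\Phi_{i-1}$ for $i\ge2$. The function $\Phi_1$ is a constant vector $e$, with $M_Re=c_0e$ and $c_0\ge1$. In an eigenbasis of $M_R$, the $e$-component of $\Phi_2'(Y)$ is $-1/c_0$.
\item (incoming waves) There are $m=k^3$ distinct numbers $c_j\ge1$, and vectors $r_j$ and $\delta$, with
\[
M_Rr_j=c_jr_j,\qquad M_L(r_j+\delta)=c_j(r_j+\delta),\qquad j=1,\dots,m.
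\]
For some smooth $\chi$, equal to $1$ for $y\le-Y$ and to $0$ for $y\ge Y$, we have $\Pi L(\chi\delta)=\Phi_k$.
\end{enumerate}

\begin{remark}
In (iii), $L$ acts as a differential expression, and $L(\chi\delta)$ has compact support. We will apply the semigroup only to problems with zero data and bounded, compactly supported forcing. Their classical solutions have Gaussian decay, so they are given by Duhamel's formula in $\mathbb H$.
\end{remark}

\begin{theorem}[Oscillations under Hypotheses $(\mathcal H1)$ and $(\mathcal H2)$]\label{thmA}
Assume Hypotheses $(\mathcal H1)$ and $(\mathcal H2)$. There are a smooth monotone $a^0$, equal to $-\sgn x$ for large $|x|$, and $V^0\in C_c^{k-1}(\R;\R^N)$, with the following property. For every small $\theta>0$, conclusions (i)--(iii) of Theorem \ref{main} hold for the flux \eqref{flux} and the datum $U^0=(a^0,\theta V^0,0)$.
\end{theorem}

\begin{theorem}[Existence of such systems]\label{thmB}
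For every $k\ge3$ there is a system \eqref{tri} with $N=k^3+2k$ which verifies Hypotheses $(\mathcal H1)$ and $(\mathcal H2)$.
\end{theorem}

Theorem \ref{main} follows from these two results and Lemma \ref{entropy}.

\subsection{Comparison with earlier work}

Oscillations which are present in a sequence of initial data can persist when genuine nonlinearity fails; see Serre \cite{Se} and Greenberg--Rascle \cite{GR}. For linearly degenerate $2\times2$ systems, Rascle \cite{Ra} argued that they propagate but are not created. Creation of oscillations has been observed in two space dimensions \cite{Br,FKMT}, and for viscosity matrices which destabilize constant states \cite{CP}. Jenssen's example \cite{Je} concerns blowup of amplitude or total variation in the inviscid system. The one-dimensional convex integration results \cite{CVY,Kr} produce irregular weak solutions, and make no assertion about the family \eqref{viscous}.

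Convergence to piecewise smooth solutions holds for weak shocks \cite{GX}, and for large shocks under an Evans function condition \cite{Ro}. Our shock violates that condition, because its Lopatinski determinant vanishes. The link between this determinant and small eigenvalues of the layer is well known \cite{ZS}. Barker, Freist\"uhler and Zumbrun \cite{BFZ} showed that a convex entropy does not guarantee stability of shocks. We also borrow exponential weights from Sattinger \cite{Sa}, and the storage of mass in a layer from the theory of overcompressive shocks \cite{FL}.

\section{Systems verifying Hypotheses $(\mathcal H1)$ and $(\mathcal H2)$}\label{sec:systems}

This section proves Theorem \ref{thmB}.

\subsection{Exchanging two eigenvectors}

We need an eigenvector whose waves leave the shock on both sides, although no eigenvalue of $M$ may cross $h'$. The following lemma achieves this within the constraint \eqref{GT}.

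\begin{lemma}[The exchange lemma]\label{exchange}
On any compact interval $J$ there are $g\in C_c^\infty(\operatorname{int}J)$ and smooth symmetric $2\times2$ matrices $\hat\Gamma$ and $\hat T>0$, with $\hat\Gamma'=-g'\hat T$ and $\det\hat\Gamma<0$, such that $P=\hat\Gamma\hat T^{-1}$ equals $\diag(1,-3)$ near the left endpoint, equals $\diag(-3,1)$ near the right endpoint, and satisfies $\int_JP_{12}\,da\ne0$.
\end{lemma}

\begin{proof}
Take nonnegative bumps $\beta_1,\beta_2$ of integral one inside $J$, the first supported to the left of the second. Let $g'=\beta_2-\beta_1$. Choose $\hat T>0$ equal to $I$ near the endpoints, and equal to
\[
\begin{pmatrix}1&3/\sqrt2\\3/\sqrt2&5\end{pmatrix},\qquad
\begin{pmatrix}5&3/\sqrt2\\3/\sqrt2&1\end{pmatrix}
\]
on the supports of $\beta_1$ and $\beta_2$ respectively. Start from $\hat\Gamma=\diag(1,-3)$. Then $\hat\Gamma$ runs along two segments and ends at $\diag(-3,1)$. On each segment, parameterized by $s\in[0,1]$ from its diagonal end, $\det\hat\Gamma=\frac12s^2+2s-3<0$.

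Near the left endpoint $g'=0$ and $P_{12}=(\hat T^{-1})_{12}$. If $\int P_{12}=0$, we add a small off-diagonal bump to $\hat T^{-1}$ there. This does not change $\hat\Gamma$.
\end{proof}

\subsection{Decoupled blocks}

Apply Lemma \ref{exchange} on disjoint intervals $J_1,\dots,J_k\subset(0,\frac14)$. We get matrices $P_i$ and a function $g$, which we extend by zero to $[0,\infty)$ and then to an odd function. Each $P_i$ has one positive and one negative eigenvalue. Choose smooth $\nu_-<0<\nu_+$ on $\R$ such that $i\nu_\pm$ are the eigenvalues of $P_i$ on $J_i$, and $\nu_\pm=\pm1$ for $|a|\ge\frac14$. Extend $P_i$ smoothly by $i\diag(\nu_+,\nu_-)$ to the left of $J_i$, and by $i\diag(\nu_-,\nu_+)$ to the right. (The imaginary unit will be written $\ii$.)

Let $\psi$ be smooth and odd, with $\psi=0$ on $[0,\frac14]$, $\psi'>0$ on $(\frac14,\frac12)$ and $\psi=1$ on $[\frac12,\infty)$. For a small $\kappa>0$ define
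\[
h'=\psi+\kappa g,\qquad h(1)=0,\qquad M^{(i)}=h'I+\kappa P_i+2i\psi\diag(-1,1).
\]
With $c_j=2k+1+j$, let
\[
M_0=\diag\big(M^{(1)},\dots,M^{(k)},c_1,\dots,c_m\big).
\]
We call the basis vectors of the $i$th block $e_i,u_i$, and the remaining ones $r_1,\dots,r_m$.

For small $\kappa$, the pair $(h,M_0)$ verifies Hypotheses $(\mathcal H1)$. Indeed $h\le-\frac14$ on $[-\frac12,\frac12]$, so (i) holds and we can take $Y=3$. The eigenvalues of $M^{(i)}-h'I$ are $i(\kappa\nu_\pm\pm2|\psi|)$, which gives (ii). For (iii), use $(\kappa\hat\Gamma,\hat T)$ for the $i$th block on $J_i$. Elsewhere the block is diagonal, and we continue with
\[
\Gamma'=-h''(M^{(i)}-h'I)^{-1}\Gamma,\qquad T=(M^{(i)}-h'I)^{-1}\Gamma.
\]
The diagonal entries of $\Gamma$ keep their signs, so $T>0$. The scalar blocks are treated in the same way. Denote the resulting $N\times N$ matrices by $\Gamma_0,T_0$.

Let $\bar a_0$ be the profile for $\kappa=0$, and let $D(y)$ be the value of $M_0(\bar a_0(y))$ for $\kappa=0$. This matrix is diagonal. Let $\mathbb H_0$ be the $L^2$ space with weight $G(y)=\exp(-\int_0^yD)$. The weights of the $e_i$-, $u_i$- and $r_j$-components are comparable to
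\[
e^{-(2i-1)|y|},\qquad e^{(2i+1)|y|},\qquad e^{-c_jy}.
\]
In particular the constants $e_i$ belong to $\mathbb H_0$. Fix a smooth $\hat\chi(a)$ which is $0$ for $a\le0.3$ and $1$ for $a\ge0.4$. Put $\chi=\hat\chi(\bar a)$ and $L_0=\partial_y^2-M_0(\bar a)\partial_y$.

\begin{lemma}[Spectrum of the decoupled layer]\label{blocks}
For small $\kappa$, the operator $L_0$ generates an analytic semigroup on $\mathbb H_0$. It converges exponentially in norm to a projection $\Pi_0$ onto the span of $e_1,\dots,e_k$. Moreover $\Pi_0L_0(\chi u_i)=\Lambda_ie_i$ with $\Lambda_i\ne0$.
\end{lemma}

\begin{proof}
We have $L_0=G^{-1}\partial_yG\partial_y-K\partial_y$, where $K=M_0(\bar a)-D=O(\kappa)$. The matrix $K$ is diagonal for $|y|\ge3$, so it has norm $O(\kappa)$ on $\mathbb H_0$. Thus $L_0$ is a lower order perturbation of a nonpositive self-adjoint operator, and it generates an analytic semigroup.

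Let $Z^\perp$ be the part of $Z$ orthogonal to $e_1,\dots,e_k$. Then $\|Z^\perp\|\le C\|Z'\|$, with $C$ independent of $\kappa$. This follows by integrating by parts against the exponential weights, after subtracting the value at $0$ from each $e_i$-component. For $Z=e^{\tau L_0}Z(0)$ and small $\kappa$,
\[
\tfrac12\partial_\tau\|Z^\perp\|^2=-\|Z'\|^2-(KZ',Z^\perp)\le-c\|Z^\perp\|^2 .
\]
Since $e^{sL_0}$ fixes each $e_i$, we get $\|Z(\tau+s)-Z(\tau)\|\le C\|Z^\perp(\tau)\|$ for $0\le s\le1$. The convergence follows.

For the last assertion we work in the $i$th block, with components labelled $e,u$. Suppose $\Lambda_i=0$. Then $L_0(\chi u_i)=L_0Z$ for some $Z$ in the domain of $L_0$. The function $W=(\chi u_i-Z)'$ lies in $\mathbb H_0$ and solves $W'=M^{(i)}(\bar a)W$. It is nonzero, because the $u$-component of $\chi u_i-Z$ goes from $1$ to $0$.

On $|y|\ge3$ a nonzero component $W_e$ would grow at least like $e^{(2i-1)|y|}$. Hence $W_e(\pm3)=0$. Normalize $W_u(-3)=1/G_u(-3)$. On $[-3,3]$ we then have $W_e=O(\kappa)$ and $W_u=1/G_u+O(\kappa)$, so
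\[
0=\int_{-3}^3(G_eW_e)'\,dy=\kappa\int_{-3}^3\frac{G_e}{G_u}\,(P_i)_{12}(\bar a_0)\,dy+O(\kappa^2).
\]
Where $|\bar a_0|\le\frac14$, the profile $\bar a_0$ is affine and $G_e=G_u=1$. The last integral is therefore a nonzero multiple of $\int_{J_i}(P_i)_{12}\,da$. For small $\kappa$ this is a contradiction.
\end{proof}

From now on $\kappa$ is fixed.

\subsection{Coupling the blocks}

Let $\Delta_0$ be a linear map from the span of the $e_i$ to the span of the $u_i$, and let $\delta$ lie in the span of the $u_i$. Define an $N\times N$ matrix $\Delta$ by
\[
\Delta e_i=\Delta_0e_i,\qquad\Delta u_i=0,\qquad\Delta r_j=\delta.
\]
With $R(a)=I+\hat\chi(a)\Delta$, set
\[
\Gamma=R\Gamma_0R^\top,\qquad T=RT_0R^\top-\frac{R'\Gamma_0R^\top+R\Gamma_0(R')^\top}{h''},\qquad M=h'I+\Gamma T^{-1}.
\]
The fraction is understood to be zero outside $[0.3,0.4]$, and $h''>0$ on that interval. Then \eqref{GT} holds, and $M=RM_0R^{-1}$ outside $[0.3,0.4]$. For small $\Delta$, Hypotheses $(\mathcal H1)$ remain valid. We choose $\Delta$ so that Hypotheses $(\mathcal H2)$ hold on $\mathbb H=R(\bar a)\mathbb H_0$.

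\smallskip
\underline{Step 1: the projection.}
Let $L_\Delta=R(\bar a)^{-1}LR(\bar a)$. The difference $L_\Delta-L_0$ is a first order operator with coefficients supported in $[-3,3]$. They are smooth in $\Delta$ and vanish at $\Delta=0$. So $L_\Delta$ generates an analytic semigroup on $\mathbb H_0$.

By Lemma \ref{blocks}, for some $c>0$ the resolvent of $L_0$ is uniformly bounded from $\mathbb H_0$ to the weighted $H^1$ space on the set $\{\operatorname{Re}\lambda\ge-c,\ |\lambda|\ge c/2\}$. By a Neumann series the same holds for $L_\Delta$. The Riesz projection $\Pi_\Delta$ of the circle $|\lambda|=c/2$ has rank $k$ and is smooth in $\Delta$. On its kernel the spectrum lies in $\operatorname{Re}\lambda<-c$. After decreasing $c$, the function $Z=e^{\tau L_\Delta}(I-\Pi_\Delta)F$ satisfies
\[
\|Z\|+\tau\|L_\Delta Z\|\le Ce^{-c\tau}\|F\|.
\]
Now use $\|Z\|_{C^1}\le C\|Z\|_{L^2}^{1/4}\|Z\|_{H^2}^{3/4}$ on $[-3,3]$. This gives $(\mathcal H2)$ (i) with $\Pi=R\Pi_\Delta R^{-1}$.

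\smallskip
\underline{Step 2: the Jordan chain.}
We use the basis $\Pi_\Delta e_i$ of the range of $\Pi_\Delta$. Let $\Lambda(\Delta)$ be the $k\times k$ matrix whose $i$th column represents $\Pi_\Delta L_\Delta(\chi u_i)$. It is smooth in $\Delta$, and $\Lambda(0)$ is invertible by Lemma \ref{blocks}.

Since $L$ annihilates constants and $R\Delta=\Delta$, we have $L_\Delta e_i=L_\Delta(\chi\Delta_0e_i)$. Hence $L_\Delta$ acts on the range of $\Pi_\Delta$ by the matrix $\Lambda(\Delta)\Delta_0$. The map
\[
(\Delta_0,\delta)\mapsto\big(\Lambda(\Delta)\Delta_0,\ \Lambda(\Delta)\delta\big)
\]
has an invertible derivative at the origin. By the inverse function theorem, for small $d>0$ we can choose $\Delta$ so that
\[
L_\Delta\Pi_\Delta e_1=0,\qquad L_\Delta\Pi_\Delta e_i=d\,\Pi_\Delta e_{i-1}\quad(i\ge2),\qquad\Pi_\Delta L_\Delta(\chi\delta)=d\,\Pi_\Delta e_k .
\]

Put $\Phi_i=d^{1-i}R\Pi_\Delta e_i$. As $\Lambda(\Delta)$ is invertible, the first identity gives $\Delta_0e_1=0$. Thus $L_\Delta e_1=0$ and $\Phi_1=e_1$. We have $M_Re_1=c_0e_1$ with $c_0=1+\kappa$. For $y\ge3$, the $e_1$-component $w$ of $\Phi_2'$ solves $w'-c_0w=1$ and lies in $L^2(e^{-y}dy)$. So $w=-1/c_0$ there, which proves $(\mathcal H2)$ (ii).

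Finally, $r_j$ and $r_j+\delta$ are eigenvectors of $M_R$ and $M_L$ for the eigenvalue $c_j$, and $\Pi L(\chi\delta)=d^k\Phi_k$. Multiplying the vectors $r_j$ and $\delta$ by $d^{-k}$, with $M$ unchanged, gives $(\mathcal H2)$ (iii). This proves Theorem \ref{thmB}. \qed

\section{Proof that the Hypotheses Imply Oscillations}\label{sec:proof}

\subsection{Preliminaries}

The viscous system with flux \eqref{flux} consists of a scalar equation for $a^\ep$, followed by linear equations for $V^\ep$ and $z^\ep$. It has a unique solution which is bounded on bounded time intervals. Replacing $V^0$ by $\theta V^0$ replaces $(V^\ep,z^\ep)$ by $(\theta V^\ep,\theta^2z^\ep)$. We may therefore take $\theta=1$, and for conclusion (i) we need only a bound independent of $\ep$.

Below, $0\le t\le4$ and $\ep$ is small. The positive constants $c,C$ do not depend on $\ep$, and may change from line to line.

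Let $a^0$ be smooth, odd and nonincreasing, with $a^0=-1$ on $[x_1,\infty)$. The number $x_1\in(0,1)$ will be fixed in Section \ref{sec:end}.

\begin{lemma}[Formation of the shock]\label{scalar}
There are $C,\nu>0$, independent of $x_1$, such that
\[
|a^\ep(x,t)-\bar a(x/\ep)|\le Ce^{(x_1-\nu t)/\ep}.
\]
Moreover $|a^\ep|\le1$, and $-a^\ep\sgn x\ge\frac12$ for $|x|\ge x_1+Ct+\ep$.
\end{lemma}

The proof is in the Appendix. We also use the quarter-plane problem
\[
v_t+c_0v_x=\ep v_{xx}\quad(x>Y\ep),\qquad v(x,0)=0,\qquad v(Y\ep,t)=v_0(t).
\]
Its bounded solution is $v(x,\cdot)=K_x*v_0$, where $v_0$ is extended by zero to $t<0$. The kernel $K_x$ is the inverse Gaussian probability density on $(0,\infty)$. With $\ell=x-Y\ep$, it has mean $\ell/c_0$ and variance $2\ep\ell/c_0^3$, and
\begin{equation}\label{kernel}
\int e^{-\ii\omega t}K_x(t)\,dt=\exp\Big(\frac{\ell}{2\ep}\Big[c_0-\sqrt{c_0^2+4\ii\ep\omega}\,\Big]\Big).
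\end{equation}

\subsection{The initial datum}

Fix a nonzero $\varphi\in C_c^\infty((1,2))$ with $\varphi\ge0$, and let
\[
Q(t)=\varphi(t)\sum_{l\ge0}4^{-kl}\cos(2^lt)=\int e^{\ii\xi t}\hat Q(\xi)\,d\xi .
\]
Then $Q\in C^{2k-1}$. Since $\hat\varphi$ decays rapidly,
\begin{equation}\label{dyadic}
\int_{2^l\le1+|\xi|\le2^{l+1}}|\hat Q|\,d\xi\le C4^{-kl}.
\end{equation}

Write $\gamma_j=c_j^{-2}$ and $\rho_j=2\chi'\delta-(M(\bar a)-c_j)(r_j+\chi\delta)$. The functions $\rho_j$ are supported in $[-Y,Y]$. Let $\Pi^\sharp$ be $\Pi$ followed by the quotient map modulo $\Phi_1$. On this quotient, $L$ induces a matrix $A$ with $A^{k-1}=0$. Define
\begin{align*}
B_j(\lambda)&=\Pi^\sharp\Big[e^{-\lambda y/c_j}\big(L(\chi\delta)-\lambda\rho_j/c_j\big)\Big],\\
H_j(\lambda)&=\lambda^{k-1}(\lambda+\gamma_j\lambda^2-A)^{-1}B_j(\lambda)
=\sum_{i=0}^{k-2}\frac{\lambda^{k-2-i}}{(1+\gamma_j\lambda)^{i+1}}\,A^iB_j(\lambda).
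\end{align*}
The functions $H_j$ are analytic near the imaginary axis and have real Taylor coefficients at $0$. On that axis $H_j$ and $H_j'$ grow at most polynomially. Also $H_j(0)=A^{k-2}\Phi_k=\Phi_2$.

We choose real $\alpha_1,\dots,\alpha_m$, not all zero, such that
\begin{equation}\label{cancel}
\sigma(\lambda,s):=\sum_j\alpha_jH_j(\lambda)e^{-\gamma_js}=O\big((|\lambda|+|s|)^{k+1}\big)\quad\text{near }(0,0).
\end{equation}
This is possible, since it amounts to $\frac12(k-1)(k+1)(k+2)<m$ homogeneous linear conditions. We have $\sigma(0,s)=p(s)\Phi_2$, where
\[
p(s)=\sum_j\alpha_je^{-\gamma_js}.
\]
The function $p$ vanishes to order at least $k+1$ at $0$; in particular $\sum\alpha_j=0$. It is not identically zero, because the $\gamma_j$ are distinct. Our datum is
\[
V^0(x)=\partial_x\sum_j\alpha_j\,Q^{(k-1)}(-x/c_j)\,(r_j+\delta)\ \in\ C_c^{k-1}(\R;\R^N).
\]
The signal emitted by the shock will be a multiple of
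\begin{equation}\label{mu}
\mu^\ep(t)=\sum_{l\ge0}\mu_l^\ep(t)\cos(2^lt),\qquad\mu^\ep_l(t)=\varphi(t)\,\frac{p(\ep4^lt)}{(\ep4^l)^k}.
\end{equation}
Here $\|\mu_l^\ep\|_{C^1}\le C\ep4^le^{-c\ep4^l}$, so $\sum_l\|\mu^\ep_l\|_{C^1}\le C$.

\subsection{The solution on the stationary profile}

Let $\bar V$ solve
\[
\bar V_t+(M(\bar a(x/\ep))\bar V)_x=\ep\bar V_{xx},\qquad\bar V(\cdot,0)=V^0 .
\]
Let $v$ be its $e$-component in an eigenbasis of $M_R$.

\begin{proposition}\label{frozen}
The following hold on $\R\times[0,4]$.
\begin{enumerate}[(a)]
\item $|\bar V|\le C$ and $\ep|\bar V_x|\le C(\sqrt\ep+e^{-|x|/\ep})$.
\item $|\bar V|\le Ce^{-c/\ep}$ on $\{|x|\le\frac14,\ t\le\frac12\}$ and on $\{|x|\ge C\}$.
\item $v(Y\ep,t)=-\mu^\ep(t)/c_0+v_1^\ep(t)+O(\sqrt\ep)$, where $v^\ep_1(0)=0$ and $|\partial_tv_1^\ep|\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\underline{Step 1: removing the incoming waves.}
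Let $E_j=\exp(\ii\xi t-\ep\gamma_jt\xi^2)$ and
\[
F_j(x,t)=\alpha_j\int e^{-\ii\xi x/c_j}E_j\,(\ii\xi)^{k-1}\hat Q\,d\xi .
\]
This function solves $F_t+c_jF_x=\ep F_{xx}$ with datum $\alpha_jQ^{(k-1)}(-x/c_j)$. With $y=x/\ep$, we write
\begin{equation}\label{ansatz}
\bar V=\partial_x\Big[\sum_j(r_j+\chi(y)\delta)F_j+\ep Z(y,t)\Big].
\end{equation}
The bracket solves $\Psi_t+M(\bar a)\Psi_x=\ep\Psi_{xx}$, with the required datum, provided that
\[
\ep Z_t=LZ+\mathcal F,\qquad Z(\cdot,0)=0,\qquad\mathcal F=\ep^{-1}L(\chi\delta)\sum_jF_j+\sum_j\rho_j\,\partial_xF_j .
\]
The forcing $\mathcal F$ is supported in $|y|\le Y$ and vanishes at $t=0$. For $t\le\frac12$, both $\mathcal F$ and $\mathcal F_t$ are $O(e^{-c/\ep})$, by the Gaussian decay of $F_j$ away from $\{1\le t-x/c_j\le2\}$.

Since $k\ge3$, \eqref{dyadic} gives $\int(1+|\xi|)^{k+2}|\hat Q|<\infty$. So $\partial_xF_j$ and $\partial_t\partial_xF_j$ are bounded uniformly in $\ep$. Since $\sum\alpha_j=0$,
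\[
\ep^{-1}\sum_jF_j(\ep y,t)=\sum_j\alpha_j\int\frac{e^{-\ii\ep\xi y/c_j-\ep\gamma_jt\xi^2}-1}{\ep}\,e^{\ii\xi t}(\ii\xi)^{k-1}\hat Q\,d\xi .
\]
For $|y|\le Y$ this function and its time derivative are bounded as well. Hence $\|\mathcal F\|_{\mathbb H}+\|\mathcal F_t\|_{\mathbb H}\le C$. By $(\mathcal H2)$ (i), the function
\[
(I-\Pi)Z(t)=\int_0^{t/\ep}e^{\tau L}(I-\Pi)\mathcal F(t-\ep\tau)\,d\tau
\]
and its time derivative are bounded in $C^1[-Y,Y]$.

Put $X=\Pi^\sharp Z=\sum_{i\ge2}X_i\Phi_i$. As $\Phi_1'=0$, we have shown that
\begin{equation}\label{inner}
\bar V=\sum_{i\ge2}X_i(t)\Phi_i'(y)+V_{\rm reg},\qquad|V_{\rm reg}|+|\partial_tV_{\rm reg}|\le C\qquad(|y|\le Y).
\end{equation}
Here $\ep X'=AX+\Pi^\sharp\mathcal F$ and $X(0)=0$. Because $A$ is nilpotent, $X$, $X'$ and $V_{\rm reg}$ are $O(e^{-c/\ep})$ for $t\le\frac12$.

\smallskip
\underline{Step 2: the amplified part.}
We claim that
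\begin{equation}\label{X}
X(t)=\ep^{-k}\int\sigma(\ii\ep\xi,\ep t\xi^2)\,e^{\ii\xi t}\hat Q(\xi)\,d\xi .
\end{equation}
With $\lambda=\ii\ep\xi$ we have $\ep\partial_tE_j=(\lambda+\gamma_j\lambda^2)E_j$ and
\[
\Pi^\sharp\mathcal F=\ep^{-k}\sum_j\alpha_j\int\lambda^{k-1}B_j(\lambda)E_j\hat Q\,d\xi.
\]
So the right side of \eqref{X} solves the equation for $X$. At $t=0$ it equals $\ep^{-k}\sum\alpha_j(H_j(\ep\partial)Q)(0)$. The multiplier $H_j(\ep\partial)$ is built from derivatives, translations by at most $Y\ep$, and the operator $(1+\ep\gamma_j\partial)^{-1}$, whose kernel is supported in $[0,\infty)$. Thus $H_j(\ep\partial)Q$ is supported in $[1-Y\ep,\infty)$, and \eqref{X} follows.

Let $t\in[\frac12,4]$ and $\varrho=\ep(1+\xi^2)$. By \eqref{cancel} when $\varrho\le1$, and by the exponential factors when $\varrho\ge1$,
\[
|\sigma|+\varrho\,|\nabla\sigma|\le C\varrho^{k+1}e^{-c\varrho}
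\]
at every point $(\lambda,\ep t\xi^2)$ with $\lambda\in\ii\R$ and $|\lambda|\le\ep|\xi|$. Summing over dyadic frequencies with \eqref{dyadic},
\begin{equation}\label{Xbound}
|X|\le C\sum_l\ep4^le^{-c\ep4^l}\le C,\qquad|X'|\le C\sum_l2^l\ep4^le^{-c\ep4^l}\le C\ep^{-1/2}.
\end{equation}
Likewise, replacing $\sigma(\ii\ep\xi,\cdot)$ by $\sigma(0,\cdot)$ in \eqref{X} costs at most $C\sum_l\ep2^le^{-c\ep4^l}\le C\sqrt\ep$.

The remaining symbol $p_\ep(\xi)=\ep^{-k}p(\ep t\xi^2)$ satisfies $|p_\ep'(\xi)|\le C\min(\ep|\xi|^{2k+1},|\xi|^{2k-1})$. Therefore
\[
4^{-kl}\,|p_\ep(\pm2^l+\xi)-p_\ep(2^l)|\le C(1+|\xi|)^{2k+2}\min(\ep2^l,2^{-l}).
\]
We integrate this against $|\hat\varphi(\xi)|$ and sum over $l$. The result is
\begin{equation}\label{Xmu}
X(t)=\mu^\ep(t)\Phi_2+O(\sqrt\ep).
\end{equation}
By Step 1, \eqref{Xbound} and \eqref{Xmu} also hold for $t\le\frac12$. Together with \eqref{inner} and $(\mathcal H2)$ (ii), this proves (c).

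\smallskip
\underline{Step 3: outside the layer.}
On each half-line $\pm y\ge Y$, every eigencomponent of $\bar V-\sum(r_j+\chi\delta)\partial_xF_j$ solves an equation $w_t+\varsigma w_x=\ep w_{xx}$, with a constant $|\varsigma|\ge1$ and zero initial datum. Its boundary values are controlled by \eqref{inner} and \eqref{Xbound}. The maximum principle, applied to $w$ and to its time differences, gives
\[
|\bar V|\le C,\qquad|\bar V_t|\le C\ep^{-1/2}\qquad\text{on }\R\times[0,4].
\]
It also gives $|w|\le Ce^{-c/\ep}$ for $t\le\frac12$, and $|w|\le Ce^{(1+Ct-|x|)/\ep}$. With the Gaussian decay of $F_j$, this proves (b).

At each time, $\bar V_{yy}-(M(\bar a)\bar V)_y=\ep\bar V_t=O(\sqrt\ep)$. As $\bar V$ is bounded, so is $\bar V_y$, by interpolation. On each half-line an eigencomponent $w$ of $\bar V_y$ is a bounded solution of $w'-\varsigma w=O(\sqrt\ep)$. Hence $|w|\le C(\sqrt\ep+e^{-|y|})$, which proves (a).
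\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:end}

\underline{Step 1: $V^\ep$ is close to $\bar V$.}
In the variables $(y,\tau)$ we have $V^\ep-\bar V=E_y$, where $E(\cdot,0)=0$ and
\[
E_\tau-LE=\mathcal G:=\big(M(\bar a)-M(a^\ep)\big)(\bar V+E_y).
\]
Let $t_1=2x_1/\nu$. By Lemma \ref{scalar}, for $t\le t_1$ the matrix $M(\bar a)-M(a^\ep)$ is supported in $|x|\le Cx_1$. We require $t_1\le\frac12$ and $Cx_1\le\frac14$, so that $|\bar V|\le Ce^{-c/\ep}$ there. Duhamel's formula for the heat equation and Gronwall's inequality give $\|E_y\|_\infty\le Ce^{C\tau}e^{-c/\ep}$. Since the weight of $\mathbb H$ grows at most exponentially,
\[
\|E_y\|_\infty+\|\mathcal G\|_{\mathbb H}\le Ce^{(Cx_1-c)/\ep}\qquad(t\le t_1).
\]
These constants do not depend on $x_1$. We now fix $x_1$ so small that also $Cx_1\le c/2$.

Let $\mathcal E$ be the supremum of $|E_y|$ over $|y|\le Y$, $t\le4$. For $t\ge t_1$, Lemma \ref{scalar} gives $|a^\ep-\bar a|\le Ce^{-x_1/\ep}$. Then $\mathcal G$ is supported in $|y|\le Y$, and $\|\mathcal G\|_{\mathbb H}\le Ce^{-x_1/\ep}(1+\mathcal E)$. By Hypotheses $(\mathcal H2)$, the norm of $e^{\tau L}$ from $\mathbb H$ to $C^1[-Y,Y]$ is at most $C(\tau^{-3/4}+\tau^{k-1})$. Hence
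\[
\mathcal E\le C\ep^{-k}e^{-c/\ep}(1+\mathcal E),
\]
and $\mathcal E$ is exponentially small. For $t\ge t_1$ we apply the maximum principle to the eigencomponents of $E_y$ on $\pm y\ge Y$. We conclude that
\begin{equation}\label{close}
|V^\ep-\bar V|\le Ce^{-c/\ep}\qquad\text{on }\R\times[0,4].
\end{equation}

\smallskip
\underline{Step 2: the last component is bounded.}
Let $\bar z$ solve the equation for $z^\ep$, with zero datum and with $(\bar a,\bar V)$ in place of $(a^\ep,V^\ep)$. The function $\Theta$ does not depend on $a$ in $a\ge\frac12$ or in $a\le-\frac12$. So Lemma \ref{scalar}, Proposition \ref{frozen} (b) and \eqref{close} give $|\Theta(a^\ep,V^\ep)-\Theta(\bar a,\bar V)|\le Ce^{-c/\ep}$. By Duhamel's formula, $|z^\ep-\bar z|\le C\ep^{-1/2}e^{-c/\ep}$.

The pair $W=(\bar a(x/\ep),\bar V)$ is an exact solution of the viscous form of \eqref{tri}. By Lemma \ref{entropy}, the function $\zeta=\bar z-\eta_0(W)$ satisfies
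\[
\zeta_t+c_*\zeta_x-\ep\zeta_{xx}=\ep D^2\eta_0(W_x,W_x)=O\big(1+\ep^{-1}e^{-|x|/\ep}\big),
\]
where we used Proposition \ref{frozen} (a). Define $b$ by $b(-\infty)=0$ and
\[
b'(y)=\int_y^\infty e^{c_*(y-s)-|s|}\,ds.
\]
Then $b$ is bounded and positive, and $c_*b'-b''=e^{-|y|}$. By comparison, $|\zeta|\le C(1+t+b(x/\ep))$. Thus $z^\ep$ is uniformly bounded, and conclusion (i) follows.

\smallskip
\underline{Step 3: no subsequence converges strongly.}
The function $p$ is analytic and nonzero, so it has no zero in some interval $(0,2s_0]$. For each small $\ep$ choose $\omega=2^l$ with $s_0/4<\ep\omega^2\le s_0$. Then $|\int\mu_l^\ep\,dt|\ge c$. Every other frequency $\pm2^{l'}$ in \eqref{mu} differs from $\omega$ by at least $\omega/2$. Integration by parts gives
\begin{equation}\label{coefficient}
\Big|\int e^{-\ii\omega t}\mu^\ep\,dt\Big|\ge\frac12\Big|\int\mu_l^\ep\,dt\Big|-\frac C\omega\ge c .
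\end{equation}

Let $x\in[\frac12,1]$. The datum $V^0$ vanishes on the positive half-line, so Proposition \ref{frozen} (c) gives
\[
v(x,\cdot)=-c_0^{-1}K_x*\mu^\ep+K_x*v_1^\ep+O(\sqrt\ep)\qquad\text{on }[0,4].
\]
The second term is uniformly Lipschitz in $t$. The first term vanishes for $t\le1$. Its $L^1$ norm on $(4,\infty)$ is $O(\ep)$, because $K_x$ has mass $O(\ep)$ on $(2,\infty)$ by Chebyshev's inequality. Since $\ep\omega^2\le s_0$, the modulus of \eqref{kernel} is bounded below. Together with \eqref{coefficient}, these facts yield
\[
\Big|\int_{1/2}^4e^{-\ii\omega t}v(x,t)\,dt\Big|\ge c\qquad\text{for all }x\in[\tfrac12,1]\text{ and all small }\ep.
\]
By \eqref{close}, the same holds for the $e$-component of $V^\ep$. As $\omega\to\infty$, the Riemann--Lebesgue lemma shows that $V^\ep$ cannot converge in $L^1((\frac12,1)\times(\frac12,4))$ along any sequence $\ep\to0$. This is conclusion (ii).

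\smallskip
\underline{Step 4: no limit is a weak solution.}
Suppose that $U^\ep$ converges weakly-$*$ to $(a,V,z)$ along a sequence. We work in $\R\times(\frac12,4)$, where $a^\ep\to a=-\sgn x$ almost everywhere. Along a subsequence, $-\Theta(a,V^\ep-V)$ has a weak-$*$ limit $\mathcal D$.

Since $\Theta$ is negative definite, $\mathcal D\ge0$, and $\mathcal D\not\equiv0$ by Step 3. By Proposition \ref{frozen} (b) and \eqref{close}, $\mathcal D=0$ for large $|x|$. Hence $\partial_x\mathcal D\ne0$ as a distribution. The function $\Theta$ is quadratic in $V$, so $\Theta(a^\ep,V^\ep)$ converges weakly-$*$ to $\Theta(a,V)-\mathcal D$. Passing to the limit in the equation for $z^\ep$, we obtain
\[
\partial_tz+\partial_x\big(c_*z+\Theta(a,V)\big)=\partial_x\mathcal D\ne0 .
\]
This is conclusion (iii), and Theorem \ref{thmA} is proved. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{scalar}}

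The solution $a^\ep$ is odd in $x$. By the maximum principle, $-1\le a^\ep\le0$ for $x\ge0$. Let $K=\sup|h'|$. Comparison on $x>0$ gives $a^\ep+1\le e^{(x_1+(K+1)t-x)/\ep}$, which proves the last assertion.

In the variables $(y,\tau)$, let $\mathcal A=\int_{-\infty}^y(a^\ep-\bar a)\,dy'$. This function is even in $y$ and solves
\[
\mathcal A_\tau+\beta\mathcal A_y=\mathcal A_{yy},\qquad\beta=\int_0^1h'\big(\bar a+s(a^\ep-\bar a)\big)\,ds.
\]
The quotient $h(a)/(a+1)$ extends to a continuous negative function on $[-1,0]$. So there are $y_0>0$ and $\vartheta\in(0,1]$, depending only on $h$, such that $\beta\le-2\vartheta$ for $y\ge y_0$.

Define $w$ by $w(0)=0$, $w'=Kw+1$ on $(0,y_0)$, and $w'=-\vartheta w$ on $(y_0,\infty)$. Put $\Omega(y)=\int_y^\infty w$. Then $w'-\beta w\ge1$ on $(0,y_0)$, and $w'-\beta w\ge\vartheta^2\Omega$ on $(y_0,\infty)$. Hence $e^{-\nu\tau}\Omega$ is a supersolution of the Neumann problem on $y>0$, for $\nu=\min(\vartheta^2,1/\Omega(0))$. Initially,
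\[
|\mathcal A(y,0)|\le(x_1/\ep-y)_++Ce^{-y}\le Ce^{x_1/\ep}\,\Omega(y)\qquad(y\ge0).
\]
It follows that $|\mathcal A|\le Ce^{x_1/\ep-\nu\tau}$. Since $|\beta|\le K$, the parabolic gradient estimate gives the same bound for $\mathcal A_y=a^\ep-\bar a$ when $\tau\ge1$. For $\tau\le1$ the bound is trivial. \qed

\end{document}
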